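\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\def\Z{{\bf Z}}\def\Q{{\bf Q}}\def\R{{\bf R}}\def\N{{\bf N}}\def\F{{\bf F}}
\def\Lm{\Lambda}\def\sg{\sigma}\def\ep{\varepsilon}\def\th{\theta}
\def\crl{{\rm cr}}\def\Sq{{\rm Sq}}\def\hb{\hfill$\square$}
\title{Katok's number or infinitely many closed geodesics\\ on pinched Finsler spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
{\it We prove that a bumpy Finsler metric on $S^n$, $n\ge3$, with reversibility $\lambda$ and flag curvature $(\frac{\lambda}{1+\lambda})^2<K\le1$ has either exactly $2[(n+1)/2]$ or infinitely many prime closed geodesics. In the first case their lengths are those of a Katok metric. The curvature condition can be replaced by the assumption that all closed geodesics have mean index larger than $n-1$.}
\end{abstract}

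\section{Introduction}

A. Katok \cite{Ka} found irreversible Finsler metrics on $S^n$ with only
$$N_n=2[(n+1)/2]$$
prime closed geodesics, see also \cite{Zi2}. These examples raise two questions. Can a Finsler sphere have fewer closed geodesics? D. V. Anosov \cite{An} expected that it cannot. Can it have more, but still finitely many? This is the Hofer--Zehnder problem for geodesic flows, cf. \cite{Lo2}.

On $S^2$ both questions are settled. V. Bangert and Y. Long \cite{BL} proved that two closed geodesics always exist. The alternative ``two or infinitely many'' was proved for bumpy metrics with a transversality condition in \cite{HWZ}, under a curvature condition in \cite{HP}, and in general in \cite{CGHHL}. The proofs of this alternative use surfaces of section, and so depend on the dimension being two.

Here we answer the second question in all dimensions $n\ge3$ for bumpy metrics satisfying the classical pinching condition
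\begin{equation}\label{pinch}
\Big(\frac{\lambda}{1+\lambda}\Big)^2<K\le1,\qquad \lambda=\max\{F(-v)\mid F(v)=1\}.
\end{equation}
Katok's metrics have $K=1$ and belong to this class. We only use the following consequence of (\ref{pinch}), due to H.-B. Rademacher \cite{Ra1}, \cite[Lemma 2]{Ra2}:

{\bf (M) Every closed geodesic $c$ has mean index $\hat i(c)>n-1$.}

\noindent Condition (M) also holds if $K\ge1$ and all closed geodesics are longer than $\pi$.

{\bf Theorem 1.1.} {\it Let $F$ be a bumpy Finsler metric on $S^n$, $n\ge3$, which satisfies (\ref{pinch}), or more generally (M). Then $F$ has either exactly $2[(n+1)/2]$ or infinitely many prime closed geodesics.}

In the finite case the length spectrum is that of a Katok metric.

{\bf Theorem 1.2.} {\it If the number in Theorem 1.1 is finite, then after a rescaling of $F$ the lengths of the prime closed geodesics are
$$\frac{2\pi}{1+\alpha_k},\quad\frac{2\pi}{1-\alpha_k},\qquad 1\le k\le[(n+1)/2],$$
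for some numbers $\alpha_k\in[0,1)$.}

The main step needs no non-degeneracy. It shows that the energy is perfect. Here $\overline C_*(c)$ is the rational $S^1$-equivariant critical module of $c$.

{\bf Theorem 1.3.} {\it Let $F$ be any Finsler metric on $S^n$, $n\ge3$, which satisfies (M) and has finitely many prime closed geodesics. Then $\overline C_i(c)=0$ for every closed geodesic $c$ and every $i\equiv n\bmod 2$. Moreover there are at least $n$ prime closed geodesics.}

Thus, under (M), a single non-degenerate prime closed geodesic whose index has the parity of $n$ forces infinitely many closed geodesics. We do not know how to remove (M), and Anosov's conjecture for arbitrary metrics remains open.

Earlier work for $n\ge3$ mostly concerns lower bounds. W. Wang \cite{Wa} proved that bumpy metrics with (\ref{pinch}) have at least $N_n$ prime closed geodesics, and the curvature assumption was relaxed in \cite{DLW}. Without bumpiness, (\ref{pinch}) is known to give $[n/2]+1$ of them, see \cite{DD}, and a stronger pinching gives $n$, see \cite{DX}. The upper bounds that we know of assume that all indices have the same parity, cf. \cite{DLW}, \cite{AM}.

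The closest results are those of E. \c Cineli, V. Ginzburg and B. G\"urel \cite{CGG1}, \cite{CGG2} on dynamically convex star-shaped hypersurfaces in $\R^{2n}$. They show that a non-degenerate flow with finitely many prime closed orbits has exactly $n$ non-alternating ones, and at most $n-3$ alternating ones if $n\ge3$. Their argument uses the vanishing of symplectic homology and a strong lower bound for the indices. Neither is available for Finsler spheres.

\section{Outline of the proof}

Closed geodesics are counted as in \cite{BL}: two are identified if they differ by a translation of the parameter. A metric is bumpy if all closed geodesics, including the iterates, are non-degenerate.

Suppose there are finitely many prime closed geodesics. Following E. Shelukhin \cite{Sh} and \cite{CGG1}, we combine the Smith inequality with a bound for the lengths of the bars of a barcode. The homology of the sublevel $\Lm^t$ of the loop space grows with $t$, so we first remove its expected part. This gives a complex $X_t$ with homology of bounded dimension $D(t)$ over $\F_p$. An equivariant splitting of the loop space yields $D(pt)\ge D(t)$. As in \cite{CGG1}, $D$ is then maximal on arbitrarily long intervals.

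On such intervals Smith theory locates the critical levels of the homology classes so precisely that, by (M), suitable powers of the periodicity class of Rabinowitz loop homology act almost isometrically. Comparing with small values of $t$ we get $D\equiv1$. Similar almost isometries occur for Hamiltonian pseudo-rotations \cite{GG}, and the way they control barcodes goes back to \cite{KS}.

So $X_t$ has the homology of a sphere, of dimension $e(t)$. Closed geodesics raise $e$, and its value is prescribed at the multiples of a certain number $\ell$. This gives an identity between sawtooth functions, which we solve by comparing frequencies, as is done for a different identity in \cite{CGG2}. Closed geodesics whose length is a rational multiple of $\ell$ need separate arguments.

Contents
\begin{itemize}\setlength{\itemsep}{0pt}
\item[3.] Critical modules and critical levels
\item[4.] The $\Z_p$-action on the loop space
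\item[5.] Bounded bars and almost periodicity
\item[6.] The complexes $X_t$ are homology spheres
\item[7.] Passing a level
\item[8.] Counting closed geodesics of a bumpy metric
\item[9.] Cases with rational lengths
\end{itemize}

We write $[a]$ for the integer part of $a$, and $t-$, $t+$ for numbers slightly smaller and slightly larger than $t$. The fibre of a chain map is its mapping cone, shifted down by one degree.

\section{Critical modules and critical levels}

From now on $M=S^n$ with $n\ge3$, and we assume

{\bf (F) The metric satisfies (M) and has only finitely many prime closed geodesics $c_1,\dots,c_r$.}

\noindent Let $L_a$ be the length of $c_a$, and call $\sg_a=L_a/\hat i(c_a)$ its slope. We call a number $t$ a {\it length} if it is a positive multiple of some $L_a$.

Let $\Lm$ be the space of closed $H^1$-curves, $E$ the energy, and
$$\Lm^t=\{\gamma\in\Lm\mid \sqrt{2E(\gamma)}<t\}.$$
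For a prime $p$, iteration identifies $\Lm^{t/p}$ with the fixed point set of $\Z_p\subset S^1$ in $\Lm^t$. The $S^1$-action induces an operator $\Delta$ of degree one on the homology of invariant pairs.

The critical module of a closed geodesic $c$ of length $t$ is $C_*(c)=H_*(\Lm^t\cup S^1\cdot c,\Lm^t)$. We use the following standard facts, see \cite{GM}, \cite[Section 3]{BL} and \cite[Theorem 10.1.2]{Lo1}.
\begin{itemize}
\item[(a)] $\Lm^t$ has finitely generated homology, and retracts $\Z_p$-equivariantly onto a finite-dimensional manifold. Its union with the closed geodesics of length $t$ has the homology of $\Lm^{t+}$. So $H_*(\Lm^{t+},\Lm^t)$ is the sum of their critical modules.
\item[(b)] $C_i(c)=0$ unless $|i-\hat i(c)|\le n$. Over any field, $\dim C_*(c_a^m)$ is bounded in $m$.
\item[(c)] Over $\Q$ we have $C_*(c)\cong\overline C_*(c)\otimes H_*(S^1)$, where $\overline C_*(c)$ is the $S^1$-equivariant homology of the same pair.
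\item[(d)] If $c=c_a^m$ is non-degenerate, then $C_*(c)$ is the homology of the Thom space of the negative bundle over $S^1\cdot c$. If $i(c)-i(c_a)$ is even, we call $c$ {\it good}. Then $C_*(c;\Z)$ is $\Z$ in degrees $i(c)$ and $i(c)+1$, and $\Delta=\pm m$. Otherwise $c$ is {\it bad}, and $C_*(c;\Z)$ is $\Z_2$ in degree $i(c)$. For a bumpy metric, either all iterates of $c_a$ are good or exactly the odd ones are. In the second case $c_a$ is called {\it alternating}.
\end{itemize}

Put $w_j=j(n-1)$. We call $j\ge1$ {\it orientable} if $n$ or $j$ is odd. By \cite{Zi1}, the non-zero groups $H_i(\Lm;\Z)$ are $\Z$ in degree $0$, $\Z$ in degrees $w_j$ and $w_j+1$ for orientable $j$, and $\Z_2$ in degree $w_j$ for the other $j$.

Fix a field. The spaces $H_i(\Lm^t)$, $t>0$, decompose into bars. Since $\dim H_i(\Lm)\le1$, there is at most one infinite bar of degree $i$. We denote the level at which it is born by $\crl(i)$. The Resonance Theorem of N. Hingston and H.-B. Rademacher \cite[Theorem 1.1]{HR} implies:

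{\bf Theorem 3.1.} {\it For every Finsler metric on $S^n$, $n\ge3$, and every field, $\crl(i)/i$ converges to a number $\sg>0$ as $i\to\infty$.}

We put $\ell=(n-1)\sg$ and call $c_a$ {\it resonant} if $\sg_a=\sg$. Until Section 6 these notions may depend on the field. The next lemma is immediate from (a), (b), Theorem 3.1 and (M).

{\bf Lemma 3.2.} {\it There are finitely many bars of each degree. A positive finite endpoint of a bar of degree $i$ is the length of an iterate of some $c_a$, and equals $\sg_ai+O(1)$. For the infinite bars of large degree this $c_a$ is resonant, so that $\crl(i)=\sg i+O(1)$. Every resonant $c_a$ has $L_a>\ell$.}

\section{The $\Z_p$-action on the loop space}

In this section we prove a Smith inequality adapted to the homology of $\Lm$. It rests on a homological form of the Carlsson--Cohen splitting \cite{CC}, which we derive together with its behaviour under iteration.

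Fix a prime $p$, put $G=\Z_p$, and take coefficients in $\F_p$. Let ${\cal J}_p$ consist of all $j\ge1$ if $p=2$, and of the orientable $j$ otherwise. Then $H_*(\Lm)$ has a basis with one element in degree $0$ and one in each degree $w_j$, $w_j+1$ for $j\in{\cal J}_p$.

Let $\Omega$ be the space of loops based at the north pole. For $v\in S^{n-1}$ let $f(v)\in\Omega$ run to the south pole along the meridian with direction $v$, and return along a fixed meridian. Put
$$P_j=(S^{n-1})^j,\qquad E_j=S^1\times_{\Z_j}P_j,\qquad B_j=S^1/\Z_j,$$
where $\Z_j$ permutes the factors cyclically. Then $\pi:E_j\to B_j$ is a bundle with fibre $P_j$. For $j\in{\cal J}_p$ it is orientable over $\F_p$. Define the $S^1$-map
$$g_j:E_j\to\Lm,\qquad g_j[s,v_1,\dots,v_j]=s\cdot\big(f(v_1)*\dots*f(v_j)\big),$$
where each factor takes time $1/j$. The fixed point set of $G$ in $E_{pj}$ is a copy of $E_j$. On it, $g_{pj}$ is the $p$-fold iterate of $g_j$.

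{\bf Lemma 4.1.} {\it For $j\in{\cal J}_p$, the map $g_j$ sends $[P_j]$ and $[E_j]$ to generators of $H_{w_j}(\Lm)$ and $H_{w_j+1}(\Lm)$. For orientable $j$, the operator $\Delta:H_{w_j}(\Lm;\Z)\to H_{w_j+1}(\Lm;\Z)$ is multiplication by $\pm j$.}

{\bf Proof.} The ring $H_*(\Omega)$ is polynomial on the class $U$ of $f$, and $P_j$ represents $U^j$. As $H_{w_j-n}(\Omega)=0$, the Wang sequence of $\Lm\to M$ shows that $U^j$ generates $H_{w_j}(\Lm)$. A generic point of $M$ is a regular value of the evaluation map on $E_j$, and its preimage is one copy of $P_{j-1}$. So intersection with the fibre sends $g_{j*}[E_j]$ to $\pm U^{j-1}\ne0$. The last claim follows, since $p$ is arbitrary and $\Delta[P_j]=\pm j[E_j]$. \hb

For $j\in{\cal J}_p$, integration along the fibre of $\pi$, composed with $g_j$, gives a morphism $s_j$ in the derived category of $\F_p[G]$-modules. It goes from the chain complex of $B_j$, shifted up by $w_j$, to the chain complex of $\Lm$. In Borel cohomology,
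$$s_j^*=\pi_!\,g_j^*:H_G^*(\Lm)\to H_G^{*-w_j}(B_j).$$
By Lemma 4.1, the $s_j$ and one constant loop split the chain complex of $\Lm$ equivariantly.

Let $u$ generate $H^2(BG)$. The ring $\hat H=H^*(BG)[u^{-1}]$ is one-dimensional in every degree. For $a\in H_G^*(\Lm)$ let $a^G\in H^*(\Lm)\otimes H^*(BG)$ be its restriction to the fixed point set.

{\bf Lemma 4.2.} {\it For $j\in{\cal J}_p$ there is a class $\epsilon_j\in H^*(B_j)\otimes H^*(BG)$ of degree $(p-1)w_j$, invertible in $H^*(B_j)\otimes\hat H$, such that}
\begin{equation}\label{loc}
s_j^*(a^G)=\epsilon_j\cdot s_{pj}^*(a)\qquad\mbox{\it for all }a\in H_G^*(\Lm).
\end{equation}

{\bf Proof.} Here $G$ acts trivially on $B_{pj}\cong B_j$. The embedding $P_{pj}\subset(\R^n)^{pj}$ is equivariant, and its normal bundle is the product with the permutation representation. So the normal bundle $\nu$ of $E_j$ in $E_{pj}$ satisfies $\nu\oplus\nu'\cong\nu''$, where $\nu'$ and $\nu''$ are $G$-bundles pulled back from $B_j$ without non-zero fixed vectors. Their Euler classes become invertible when $u$ is inverted. Hence the Euler class $\epsilon_j$ of $\nu$ is pulled back from $B_j$ and becomes invertible too. Now (\ref{loc}) is the localization formula for $\pi_!$, see \cite{AP}. \hb

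For $J\ge0$ let $Q_J$ be the canonical truncation of the integral singular chain complex of $\Lm$ in degrees $\le w_J+1$. It is a quotient complex with the homology of $\Lm$ in these degrees and none above. Since $H_{w_J+1}(\Lm;\Z)$ is free, the same is true after reduction mod $p$. Define
$$W_j=\mbox{fibre of }Q_j\to Q_{j-1},\qquad X_{t,J}=\mbox{fibre of }\{\mbox{chains on }\Lm^t\}\to Q_J.$$
All these are modules over the chains on $S^1$. The complex $W_j$ has the homology of $\Lm$ in degrees $w_j$, $w_j+1$, and there are exact triangles $X_{t,j}\to X_{t,j-1}\to W_j$. Over a field,
\begin{equation}\label{dim}
\begin{split}
\dim H_*(X_{t,J})={}&\#\{\mbox{finite bars containing }t\}\\
&+\#\{i>w_J+1\mid\crl(i)<t\}+\#\{i\le w_J+1\mid\crl(i)\ge t\}.
\end{split}
\end{equation}

Let $X$ be a complex of $\F_p[G]$-modules with finite-dimensional homology. Denote by $\rho(X)$ the dimension of $H_G^*(X)[u^{-1}]$ in degree zero. The spectral sequence $H^*(G;H^*(X))\Rightarrow H_G^*(X)$ gives $\rho(X)\le\dim H_*(X)$.

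{\bf Proposition 4.3.} {\it With coefficients in $\F_p$,}
$$\dim H_*(X_{t,J})\ge\rho(X_{t,J})=\dim H_*(X_{t/p,[J/p]}).$$

{\bf Proof.} The localization theorem and (a) give $H_G^*(\Lm^t)[u^{-1}]=H^*(\Lm^{t/p})\otimes\hat H$. For $j>J$ the morphism $s_j$ becomes zero in $Q_J$, because $w_j>w_J+1$. So $H_G^*(Q_J)$ consists of the classes $a\in H_G^*(\Lm)$ with $s_j^*a=0$ for all $j>J$.

If $p\nmid j$, then $G$ acts freely on $B_j$, and the corresponding summand disappears when $u$ is inverted. By (\ref{loc}), restriction to the fixed point set therefore identifies $H_G^*(Q_J)[u^{-1}]$ with $H^*(Q_{[J/p]})\otimes\hat H$. Thus the localized map $H_G^*(Q_J)\to H_G^*(\Lm^t)$ is the restriction $H^*(Q_{[J/p]})\to H^*(\Lm^{t/p})$, tensored with $\hat H$. The equality follows by comparing kernels and cokernels. \hb

\section{Bounded bars and almost periodicity}

We keep the field $\F_p$. Let $R_i^t$ be the Rabinowitz Floer homology of the unit cosphere bundle of $F$, in degree $i$ and with action below $t\in\R\cup\{\infty\}$. This is a persistence module which changes only when $t$ passes $0$ or $\pm$ a length. We use three known properties.
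\begin{itemize}
\item[(R1)] There are associative, graded commutative products $R_i^s\otimes R_j^t\to R_{i+j-n}^{s+t}$, compatible with the persistence maps, and a unit $1\in R_n^t$ for $t>0$. See \cite[Section 10]{CO}.
\item[(R2)] For $0<t\le\infty$ there is an exact sequence, natural in $t$,
$$H^{-i}(\Lm)\to H_i(\Lm^t)\to R_i^t\to H^{1-i}(\Lm)\to H_{i-1}(\Lm^t),$$
in which $[M]$ maps to $1$. For $t<0$ we have $R_i^t\cong H^{1-i}(\Lm,\Lm^{-t})$, compatibly with the maps to $H^{1-i}(\Lm)$. See \cite{CFO} and \cite[Section 9]{CO}, combined with the filtered isomorphism between symplectic and loop space homology \cite{AS}, \cite{GX}. No twisted coefficients occur, since $S^n$ is spin.
\item[(R3)] The ring $R^\infty$, which does not depend on $F$, contains an invertible element $\Theta$ of degree $n+2(n-1)$. For the round metric, $\Theta^{\pm1}$ come from the manifolds of orbits of periods $\pm2\pi$. See \cite{Ue} for $p=2$ and \cite{CHO} for general coefficients.
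\end{itemize}

By (R2), $R_i^t=H_i(\Lm^t)$ for $i\ge2$, $t>0$, and $R_i^t=0$ for $i\ge2$, $t<0$. For $k\ge1$ the class $\Theta^k$ generates $H_{w_{2k+1}+1}(\Lm)$, and $\Theta^{-k}$ generates $H^{w_{2k-1}}(\Lm)$. Put
$$\tau_k^+=\crl(w_{2k+1}+1),\qquad\tau_k^-=\crl(w_{2k-1}).$$
Then $\Theta^k$ comes from $R^t$ for $t>\tau_k^+$, and $\Theta^{-k}$ comes from $R^t$ for $t>-\tau_k^-$. Their product is non-zero, so
\begin{equation}\label{order}
\tau_k^-\le\tau_k^+.
\end{equation}

{\bf Lemma 5.1.} {\it The lengths of the finite bars of $H_*(\Lm^t)$ are bounded.}

{\bf Proof.} Let $C$ bound the lengths of the finite bars of degree at most $2n-1$. Let $x\in H_i(\Lm^t)$ vanish in $\Lm$, with $i$ large. Choose $k$ with $2\le i-w_{2k}\le2n-1$, and representatives of $\Theta^{\pm k}$ at the levels $\pm\tau_k^\pm+1$. Both $\Theta^{-k}x$ and $\Theta^k\Theta^{-k}-1$ vanish in $R^\infty$ and have degree in $[2,2n-1]$. So they vanish when the level is raised by $C+1$. By associativity, $x$ vanishes at the level $t+\tau_k^+-\tau_k^-+C+3$.

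By Theorem 3.1, $\tau_k^+-\tau_k^-=o(k)$. So the finite bars of degree $i$ have length $o(i)$. For large $i$ their two endpoints must then belong to the same slope, and Lemma 3.2 gives the bound. \hb

We call $k\in\N$ an {\it $\eta$-return} if $2k\ell$ lies within $\eta$ of a multiple of each $L_a$. The $\eta$-returns divisible by a given integer have bounded gaps, because a rotation of a torus is minimal on every orbit closure. Put $s=\frac12\min(\ell,L_1,\dots,L_r)$ and let $\eta<s/10$.

{\bf Lemma 5.2.} {\it Let $k$ be a large $\eta$-return such that $|\tau_k^\pm-2k\ell|\le\eta$. Then $H_*(X_{2k\ell+s,\,2k})$ is one-dimensional.}

{\bf Proof.} The module $R^t$ is constant on $(0,2s)$ and on $(2k\ell+\eta,\,2k\ell+2s-\eta)$. Represent $\Theta^{\pm k}$ at the levels $\pm2k\ell+2\eta$. The product of these representatives lies in $R_n^{4\eta}=H_n(M)$, so it is the unit. Multiplication by them therefore gives mutually inverse isomorphisms
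$$R_i^s\cong R_{i+w_{2k}}^{2k\ell+s},$$
compatible with the automorphisms $\Theta^{\pm k}$ of $R^\infty$.

The map $H_i(M)\to H_i(\Lm)$ is injective, and onto for $i\le1$. By (R2) and the five lemma, $R_i^s\to R_i^\infty$ is injective, and onto for $i\le1$. In degrees $\ge2$ its image is spanned by the unit. Hence, for $i\ge2$, the map $H_i(\Lm^{2k\ell+s})\to H_i(\Lm)$ is injective. It is onto for $i\le w_{2k}+1$, and in higher degrees its image is spanned by $\Theta^k$. For $i\le1$ it is bijective, since $k$ is large. Now apply (\ref{dim}). \hb

\section{The complexes $X_t$ are homology spheres}

Let $\Sigma$ be the union of $\ell\N$ and the set of lengths. For $t\notin\Sigma$ put $X_t=X_{t,[t/\ell]}$.

{\bf Theorem 6.1.} {\it The number $\ell$ is the same for $\Q$ and all fields $\F_p$. For every $t\notin\Sigma$, the integral homology of $X_t$ is $\Z$ in a single degree $e(t)$, and $e(t)\equiv n\bmod2$.}

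{\bf Proof.} Fix $p$, use the number $\ell$ belonging to $\F_p$, and put $D(t)=\dim H_*(X_t;\F_p)$.

{\bf Step 1.} {\it Long intervals on which $D$ is maximal.}

By (\ref{dim}), (b) and Lemmas 3.2 and 5.1, the function $D$ is bounded. It attains its maximum $D_0$ on an open interval $I$ disjoint from $\Sigma$. Proposition 4.3 gives $D(t)\ge\rho(X_t)=D(t/p)$, and we have $p\Sigma\subset\Sigma$. By induction on $b\ge1$,
\begin{equation}\label{max}
D(t)=\rho(X_t)=D_0\qquad\mbox{for }t\in p^bI\setminus\Sigma.
\end{equation}

{\bf Step 2.} {\it If $j$ is odd, $p\nmid j$ and $j\ell\in p^bI$, then $\crl(w_j+1)\le j\ell\le\crl(w_j)$.}

Let $\beta(t)$ be the number of those classes of degrees $w_j$ and $w_j+1$ which are born before $t$. By (\ref{dim}),
$$\dim H_*(X_{t,j-1})-\dim H_*(X_{t,j})=2\beta(t)-2.$$
As $[(j-1)/p]=[j/p]$, the two complexes have the same value of $\rho$, which is a lower bound for both dimensions. By (\ref{max}) this bound is attained by $X_{t,j}$ for $t=j\ell+$, and by $X_{t,j-1}$ for $t=j\ell-$. So $\beta(j\ell+)\ge1\ge\beta(j\ell-)$. Finally $\crl(w_j+1)\le\crl(w_j)$, because $\Delta$ preserves sublevels and, by Lemma 4.1, maps one generator to the other. This proves the claim.

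{\bf Step 3.} {\it $D_0=1$.}

Choose $\eta<s/10$ such that $L_a>\ell+\eta$ for all resonant $c_a$. For large $b$ there is a large $\eta$-return $k$, divisible by $p$, with $(2k\pm1)\ell\in p^bI$. Step 2 and (\ref{order}) give
$$(2k-1)\ell\le\tau_k^-\le\tau_k^+\le(2k+1)\ell.$$
By Lemma 3.2, $\tau_k^\pm$ are lengths of iterates of resonant geodesics. Each of these has just one iterate with length in the above interval, and that length is within $\eta$ of $2k\ell$. So Lemma 5.2 applies, and $D_0=D(2k\ell+s)=1$.

{\bf Step 4.} {\it Integral homology.}

It follows that $\dim H_*(X_t;\Q)\le1$. If the number $\ell$ belonging to $\Q$ were different, then (\ref{dim}) over $\Q$ would be unbounded in $t$. So $\ell$ does not depend on $p$. By (c), the Euler characteristic of $X_t$ is $\chi(M)-1=(-1)^n$. Its integral homology is finitely generated, and its homology mod $p$ has dimension at most one for every $p$. The theorem follows. \hb

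\section{Passing a level}

Let $t\in\Sigma$. We use the following notation in the rest of the paper:
$$X=X_{t-},\qquad X'=X_{t+},\qquad e=e(t-),\qquad e'=e(t+).$$
Let $Y$ be the chain complex of $(\Lm^{t+},\Lm^t)$. If $t=j\ell$, put $X''=X_{t+,j-1}$ and $W=W_j$. Otherwise put $X''=X'$ and $W=0$. There are exact triangles
\begin{equation}\label{tri}
X\to X''\to Y,\qquad X'\to X''\to W.
\end{equation}
So over any field
\begin{equation}\label{size}
\dim H_*(Y)\le2+\dim H_*(W).
\end{equation}
Let $h(q)$ be the sum of the Poincar\'e polynomials of $\overline C_*(c)$ over the closed geodesics of length $t$. Put $v(q)=q^{w_j}$ if $t=j\ell$ with $j$ orientable, and $v=0$ otherwise.

{\bf Lemma 7.1.} {\it One of the following holds:
\begin{itemize}\setlength{\itemsep}{0pt}
\item[(i)] $h=v$ and $e'=e$;
\item[(ii)] $h=v+q^{e+1}$ and $e'=e+2$;
\item[(iii)] $h=0$, $v=q^{e-1}$ and $e'=e-2$.
\end{itemize}}

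{\bf Proof.} We use rational $S^1$-equivariant cohomology. For $X$ and $X'$ it is free of rank one over $H^*(BS^1)$, with Poincar\'e series $S=q^e/(1-q^2)$ and $S'=q^{e'}/(1-q^2)$. For $Y$ and $W$ it is finite-dimensional, with series $h$ and $v$, by (c) and Lemma 4.1. So in the exact sequences of (\ref{tri}) the cohomologies of $Y$ and of $W$ both map onto the torsion submodule of the cohomology of $X''$. Let $T$ be the series of this submodule. Then the series for $X''$ equals
$$S+(1+q^{-1})T-q^{-1}h=S'+(1+q^{-1})T-q^{-1}v.$$
Hence $q^{e'}-q^e=(q-q^{-1})(h-v)$, and so $e'-e=2(h(1)-v(1))$. By (\ref{size}), $h(1)-v(1)$ is $0$, $1$ or $-1$. This gives the three cases. \hb

{\bf Proof of Theorem 1.3.} The numbers $e+1$, and $w_j$ for orientable $j$, have the parity of $n-1$. So Lemma 7.1 gives the first claim.

Let $k$ be a large $\eta$-return with $\eta$ small. Consider a closed geodesic with length in $[(2k-1)\ell,(2k+1)\ell]$, whose module $\overline C_*$ is non-zero in a degree within $n$ of $w_{2k}$. By (b) it is an iterate of a resonant $c_a$. So it is the unique iterate of $c_a$ with length near $2k\ell$. In particular case (iii) holds at $t=(2k\pm1)\ell$, and
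\begin{equation}\label{ends}
e\big((2k-1)\ell+\big)=w_{2k}-n,\qquad e\big((2k+1)\ell-\big)=w_{2k}+n.
\end{equation}
Thus case (ii) occurs in between for each of the $n$ values $e=w_{2k}-n,\,w_{2k}-n+2,\dots,w_{2k}+n-2$. This gives $n$ closed geodesics as above with different lengths. They are iterates of different prime closed geodesics. \hb

\section{Counting closed geodesics of a bumpy metric}

From now on $F$ is bumpy, and scaled so that $\ell=1$. Every closed geodesic contributes $2$ to $\dim H_*(Y;\F_2)$. So (\ref{size}) gives:
\begin{equation}\label{two}
\mbox{at most two closed geodesics have length $t$, and at most one if $t\notin\N$.}
\end{equation}

We form a list ${\cal A}$ of numbers $x$ with signs $\ep$. It contains $x_a=1/L_a$ with sign $+1$ for every $a$, and in addition $x_a/2$ with sign $-1$ if $c_a$ is alternating. The sum $N$ of all signs is the number of non-alternating prime closed geodesics. For $t\notin\Sigma$ there are $\sum_{\cal A}\ep[tx]$ good closed geodesics shorter than $t$. Since $e=n$ for small $t$, Lemma 7.1 gives
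\begin{equation}\label{e}
e(t)=n+2\sum_{\cal A}\ep[tx]-2\,\#\{j<t\mid j\mbox{ orientable}\}.
\end{equation}
So $e(t)$ is linear up to a bounded error, and by (\ref{ends}) it equals $(n-1)t+O(1)$. By Lemma 7.1 the same estimate holds for the index of a good closed geodesic of length $t$. Hence every $c_a$ is resonant, and $0<x_a<1$.

Let $\psi(y)=y-[y]-\frac12$ for $y\notin\Z$, and $\psi(y)=0$ for $y\in\Z$. For $j\in\N$ put
$$\Psi(j)=\sum_{\cal A}\ep\,\psi(jx),\qquad\delta(j)=\tfrac12\big(e(j-)+e(j+)\big)-w_j\in\Z.$$
Since $\delta$ is bounded, the linear terms in (\ref{e}) cancel, and for both parities of $n$ we get
\begin{equation}\label{delta}
\delta(j)=N_n-N-2\Psi(j).
\end{equation}
We write $\Psi=\Psi_{\rm rat}+\Psi_{\rm irr}$, according to whether $x$ is rational or not.

{\bf Lemma 8.1.} {\it If $j$ is not a length, then $\delta(j)=0$. If $j$ is moreover orientable, then $\crl(w_j+1)<j$ over every field.}

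{\bf Proof.} Here $X''\simeq X$. For orientable $j$ we are in case (iii), so $e=w_j+1$ and $e'=w_j-1$. The map $H_{w_j+1}(X;\Z)\to H_{w_j+1}(W;\Z)$ is onto, because $H_{w_j}(X';\Z)=0$. For non-orientable $j$ we have $e'=e$. By parity $H_{w_j-1}(X';\Z)=0$, so $H_{w_j}(X;\Z)$ maps onto $H_{w_j}(W;\Z)=\Z_2$. Hence $e=w_j$. \hb

{\bf Lemma 8.2.} {\it We have $N=N_n$ and $\Psi_{\rm rat}\equiv0$. The prime closed geodesics of rational length are described by one of the following cases.

{\bf Case 0.} There are none.

{\bf Case I.} There is one. It is non-alternating and has length $2$.

{\bf Case II.} There are two. They are non-alternating, their reciprocal lengths have sum $1$, and $n$ is odd.

{\bf Case III.} There are two. One is alternating of length $2$, the other non-alternating of length $4$.}

{\bf Proof.} Let $S$ be a common denominator of the rational numbers in ${\cal A}$. Suppose $j$ is not a length. Then no positive integer congruent to $\pm j$ mod $S$ is a length. The function $\Psi_{\rm irr}$ has mean zero on every residue class. So (\ref{delta}) and Lemma 8.1 give $N_n-N=\pm2\Psi_{\rm rat}(j)$ with both signs. This applies to $j=1$. Hence $N=N_n$, and $\Psi_{\rm rat}(j)=0$ whenever $j$ is not a length.

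Rational lengths have common multiples, so by (\ref{two}) there are at most two rational $x_a$. A non-alternating $c_a$ contributes $x_a-\frac12$ to $\Psi_{\rm rat}(1)=0$, and an alternating one contributes $x_a/2$. This leaves Cases 0 and I, two non-alternating geodesics with $x+x'=1$, or a non-alternating and an alternating one with $x=(1-x')/2$.

In the third situation two good closed geodesics have the same even length. By Lemma 7.1 this needs $v\ne0$, so $n$ is odd. In the last situation $\Psi_{\rm rat}(2)=\psi(2x')-2\psi(x')$, which is $\pm\frac12$ unless $x'=\frac12$. But if $x'\neq\frac12$, then $2$ is not a length and $\Psi_{\rm rat}(2)=0$. So $x'=\frac12$ and $x=\frac14$. In each of the four cases $\Psi_{\rm rat}$ vanishes identically. \hb

Thus $\delta=-2\Psi_{\rm irr}$. Map $\Z$ to a torus by $j\mapsto(j/4,\,(jx)_{x\in\cal A})$, and let ${\cal K}$ be the closure of the image. The image of $\N$ is dense in ${\cal K}$. The function $-2\Psi_{\rm irr}$ extends to an odd function on ${\cal K}$, which is continuous at the images of the non-zero integers. As $\delta$ has integer values, we obtain:
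\begin{equation}\label{odd}
\mbox{if $j'\in\N$ is close enough to $\pm j$ in ${\cal K}$, then $\delta(j')=\pm\delta(j)$.}
\end{equation}

We will also use the square wave $\phi(y)=2\psi(2y)-4\psi(y)$. It satisfies $\phi(-y)=\phi(y+\frac12)=-\phi(y)$.

{\bf Lemma 8.3.} {\it (i) Let $x$ run through irrational numbers which are distinct up to sign and modulo $\Z$. Then the functions $j\mapsto\psi(jx)$ on $\N$ are linearly independent.

(ii) Let $x$ run through irrational numbers which are distinct up to sign and modulo $\frac12\Z$. Then the functions $j\mapsto\phi(jx)$ on the odd $j\in\N$ are linearly independent.}

{\bf Proof.} Among the numbers occurring in a non-trivial relation, choose an $x$ which is not equivalent to $kx'$ for any $k\ge2$ and any occurring $x'$. It exists, since otherwise one of the numbers would be equivalent to a proper multiple of itself, and so be rational. Multiply the relation by $\exp(-2\pi i\,jx)$ and take the mean over $j$. By Weyl's equidistribution theorem only the first Fourier coefficient of the term belonging to $x$ contributes. It is non-zero, which is a contradiction. \hb

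\section{Cases with rational lengths}

We prove that $\delta\equiv0$ in Case II, and that Cases I and III do not occur. In these two cases no odd integer is a length, and every even integer is the length of exactly one good closed geodesic. There is a further, bad one only in Case III and for multiples of $4$.

\subsection{Odd dimensions}

{\bf Lemma 9.1.} {\it Let $n$ be odd. Suppose that $j\in\N$ is a length, that all closed geodesics of length $j$ are good, and that $e(j-)>w_j$. Then there is only one of them, and $H_{w_j+1}(X;\Z)\to H_{w_j+1}(W;\Z)$ is non-zero.}

{\bf Proof.} Put $w=w_j$ and use integer coefficients. By Lemma 7.1, one of the geodesics, say $c_a^m$, has index $w$. A second one would have index $e+1\ge w+2$. Also $e'\ge e\ge w+1$. By (\ref{tri}), in degrees $w$ and $w+1$ the homology of $X''$ maps onto that of $Y$ and onto that of $W$. In degree $w$ both maps are bijective.

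If $H_{w+1}(X)\to H_{w+1}(W)$ were zero, we would obtain an isomorphism from $C_*(c_a^m)$ to $H_*(W)$ commuting with $\Delta$. Then $m=j$ by (d) and Lemma 4.1, which contradicts $L_a>1$.

If there were two geodesics, then $e'\ge w+3$, and $H_{w+1}(X'')\cong H_{w+1}(W)=\Z$. Its surjection onto $H_{w+1}(Y)=\Z$ would be injective. So $H_{w+1}(X)$ would map to zero, which we have just excluded. \hb

{\bf Proposition 9.2.} {\it In Case II we have $\delta\equiv0$.}

{\bf Proof.} If $j$ is a length, then two good closed geodesics have this length. Lemma 9.1 gives $e\le w_j-1$, so $\delta(j)=e+1-w_j\le0$. By Lemma 8.1, $\delta\le0$ everywhere. Now use (\ref{odd}). \hb

{\bf Proposition 9.3.} {\it For odd $n$, Cases I and III do not occur.}

{\bf Proof.} For $j\equiv2\bmod4$ we have $e'=e$, and $\delta(j)=e-w_j$ is odd. By (\ref{odd}) there is $j_0\equiv2\bmod4$ with $\delta(j_0)>0$. There is also a neighbourhood ${\cal U}$ of $-j_0$ in ${\cal K}$ such that all $j\in\N$ lying in ${\cal U}$ satisfy $j\equiv2\bmod4$ and $\delta(j)<0$.

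Let $j\in\N$ lie in ${\cal U}$, and let $p$ be a prime. At the level $j$ we have $e<w_j$, so $X\to W$ is zero in homology, and $H_*(X_{j-,j};\F_p)$ has dimension $3$. By Proposition 4.3, $H_*(X_{pj-,pj};\F_p)$ has dimension at least $3$. So $X\to W$ is zero in homology mod $p$ at the level $pj$ as well. That is,
\begin{equation}\label{late}
\crl(w_{pj}+1)\ge pj\qquad\mbox{over }\F_p.
\end{equation}

On the other hand, by Lemma 9.1 we have $\crl(w_{j_0}+1)<j_0$ over $\F_p$ for all large $p$. The lengths are discrete, so $\crl(w_{j_0}+1)<j_0-3\eta$ for some $\eta>0$ independent of $p$. We may assume $L_a>1+\eta$ for all $a$. If $k$ is an $\eta$-return, there is no length in $(2k+\eta,2k+1]$. So Lemma 8.1 gives $\tau_k^+\le2k+\eta$ over every $\F_p$. Multiplying by $\Theta^k$ we obtain
\begin{equation}\label{early}
\crl(w_{j_0+2k}+1)<j_0+2k\qquad\mbox{over $\F_p$, for all large $p$.}
\end{equation}

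Choose a large prime $p$ congruent to $-1$ modulo the number of components of ${\cal K}$. The identity component is a torus, so $p\,{\cal U}$ contains the whole component of $j_0$. Hence there is a large $j\in\N$ in ${\cal U}$ with $pj$ as close to $j_0$ in ${\cal K}$ as we wish. Then $pj=j_0+2k$ for an $\eta$-return $k$, and (\ref{late}) contradicts (\ref{early}). \hb

\subsection{Even dimensions}

Now let $n$ be even, and assume Case I or Case III. For even $j$ the integral homology of $W_j$ is $\Z_2$ in degree $w_j$. We have $e'=e+2$, the good closed geodesic of length $j$ has index $e+1$, and $\delta(j)=e+1-w_j$ is odd. We take $p=2$, write $H^*(BG)=\F_2[\th]$, and use coefficients in $\F_2$ unless we say otherwise.

{\bf Lemma 9.4.} {\it Let the even number $j$ be the length of only one closed geodesic. Then either $\delta(j)=1$, $\dim H_*(X'')=3$ and $\crl(w_j)<j$, or $\delta(j)=-1$ and $\dim H_*(X'')=1$.}

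{\bf Proof.} Use integer coefficients. By the first triangle in (\ref{tri}), the homology of $X''$ consists of $\Z$ in degree $e+2$ and a quotient of $H_e(X)$ in degree $e$. By the second triangle, $H_{w_j}(X'')$ maps onto $H_{w_j}(W)=\Z_2$. So $w_j$ is $e$ or $e+2$. If $w_j=e$, then $H_e(X'')\cong H_e(W)=\Z_2$, and $H_e(X)$ maps onto it. If $w_j=e+2$, then $H_e(X'')=0$. \hb

{\bf Lemma 9.5.} {\it In Case III, let $j\equiv2\bmod4$ and $\delta(2j)>0$. Then $\delta(j)=-1$ and $\delta(2j)=1$.}

{\bf Proof.} Put $w=w_j$, which is even. The notation of Section 7 refers to the level $2j$, so that $e\ge2w$. The closed geodesics of length $2j$ are a good one $z$ of odd multiplicity, and a bad one $y=y_0^2$, whose index is even. Put
$$A=\Lm^{2j}\cup S^1\cdot z,\qquad A'=A\cup S^1\cdot y.$$
Their fixed point sets are $\Lm^j$ and $\Lm^j\cup S^1\cdot y_0$.

{\bf Step 1.} {\it The cohomology of $(\Lm,A)$.}

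With integer coefficients, the second triangle in (\ref{tri}) shows that $H_*(X'')$ is $\Z_2$ in degree $2w$ and $\Z$ in degree $e+2$. In even degrees it maps onto $H_*(Y)$, and $H_{e+2}(Y)$ contains $C_{e+2}(z)=\Z$. So $y$ has index $2w$, and $H_{2w}(X'')\to H_{2w}(Y)$ is bijective. Hence $H_e(X)\to H_e(X'')$ is zero, and the connecting map $C_{e+1}(z)\to H_e(X)$ is an isomorphism. Therefore the fibre $Z$ of the map from the chains on $A$ to $Q_{2j-1}$ has homology only in degree $e+2$.

The chain complex of $(\Lm,A)$ is the cone of the map from $Z$ to the fibre of $\{\mbox{chains on }\Lm\}\to Q_{2j-1}$. By the splitting of Section 4 we conclude that
\begin{equation}\label{split}
(s_i^*)_{i\ge2j}:H_G^*(\Lm,A)\to\prod_{i\ge2j}H_G^{*-w_i}(B_i)\quad\mbox{is bijective in degrees }\le e+1,
\end{equation}
and that $s_i^*$ vanishes on $H_G^*(\Lm,A)$ for $i<2j$.

{\bf Step 2.} {\it $\delta(j)=-1$.}

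Let $\xi_0,\xi_1\in H_G^*(\Lm,A)$, of degrees $2w$ and $2w+1$, correspond under (\ref{split}) to the generators of $H^0(B_{2j})$ and $H^1(B_{2j})$. Let $a_0$ and $a_1$ generate $H^w(\Lm)$ and $H^{w+1}(\Lm)$. The leading term of $\epsilon_j$ is $\th^w$. So by (\ref{loc}) the images of $\xi_0^G$ and $\xi_1^G$ in $H^*(\Lm)\otimes\F_2[\th]$ are
$$\th^wa_0+{\rm const}\cdot\th^{w-1}a_1\qquad\mbox{and}\qquad\th^wa_1.$$
They vanish on $\Lm^j$. Thus $\crl(w)\ge j$, and Lemma 9.4 gives $\delta(j)=-1$.

{\bf Step 3.} {\it $\delta(2j)=1$.}

By Step 2, $e(j-)=w-2$. So $H^*(\Lm,\Lm^j)$ vanishes below degree $w-1$, is spanned by a class $\kappa$ in degree $w-1$, and is isomorphic to $H^*(\Lm)$ in degrees $\ge w$. As $\kappa$ maps to zero in $H^*(\Lm)$, we have $\Sq^2\kappa=0$.

Since $H_{2w}(X')=0$, the generator of $H^{2w+1}(\Lm)$ is non-zero on $A'$. So $\xi_1$ is non-zero in $H_G^*(A',A)$. By the Thom isomorphism this is a free $\F_2[\th]$-module, and so it restricts injectively to the fixed pair. The cohomology of that pair lies in degrees $w-1$ and $w$, because $i(y_0)=w-1$. Hence $\xi_1^G$ must involve $\kappa$:
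$$\xi_1^G=\th^wa_1+\th^{w+2}\kappa.$$
Put $b=\Sq^2\xi_1+\binom w2\th^2\xi_1$. Since $w$ is even and $\binom{w+2}2-\binom w2$ is odd, the Cartan formula gives
$$b^G=\th^{w+4}\kappa+\th^w\Sq^2a_1\ne0.$$
By (\ref{loc}), $s_{2j}^*b=0$. For $i>2j$ the class $s_i^*b$ has degree $2w+3-w_i$. This is negative unless $n=4$ and $i=2j+1$. In that case $s_i^*b$ is the value on $[P_i]$ of a class in the image of $\Sq^2$, and this is zero because $P_i$ is a product of spheres.

So $b$ is a non-zero class of degree $2w+3$ in the kernel of (\ref{split}). Therefore $e+1<2w+3$. This means $e=2w$ and $\delta(2j)=1$. \hb

{\bf Proposition 9.6.} {\it For even $n$, Cases I and III do not occur.}

{\bf Proof.} Let $j\equiv2\bmod4$. In Case I, if $\delta(j)=1$, then Lemma 9.4 and Proposition 4.3 give $\dim H_*(X_{2j+,\,2j-1})\ge3$, and so $\delta(2j)=1$. In Case III we have Lemma 9.5. The opposite signs are covered by (\ref{odd}). Thus there is a constant $\mu=\pm1$ with $\delta(2j)=\mu\,\delta(j)$ for all $j\equiv2\bmod4$.

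Put $\Phi(j)=\sum\ep\,\phi(jx)=2\delta(j)-\delta(2j)$, where the sum runs over the irrational $x\in{\cal A}$. For odd $j$ we have $\delta(j)=0$, and hence
$$\Phi(2j)=(2-\mu)\,\delta(2j)=(\mu-2)\,\Phi(j).$$
Consider real numbers up to sign and modulo $\frac12\Z$. Let ${\cal B}$ be the set of classes containing an odd number of the irrational entries of ${\cal A}$. Since $\mu-2$ is odd, Lemma 8.3(ii) shows that every element of ${\cal B}$ is the double of an element of ${\cal B}$. So doubling permutes the finite set ${\cal B}$. No irrational class is periodic under doubling, so ${\cal B}$ is empty, and ${\cal A}$ has an even number of irrational entries. But their signs add up to $N_n-1$, which is odd. \hb

We can now complete the argument.

{\bf Proof of Theorems 1.1 and 1.2.} Suppose that the number of prime closed geodesics is finite, so that (F) holds. By Lemma 8.2 and Propositions 9.3 and 9.6 we are in Case 0 or Case II. By Lemma 8.1 and Proposition 9.2, $\Psi_{\rm irr}$ vanishes on $\N$.

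The irrational entries of ${\cal A}$ lie in $(0,1)$, and by (\ref{two}) they are pairwise different. Lemma 8.3(i) therefore shows that with each irrational $x$ the number $1-x$ occurs in ${\cal A}$, and with the same sign. Entries of sign $-1$ are smaller than $\frac12$, so there are none among the irrational ones. In Cases 0 and II there are none among the rational ones either. Thus no $c_a$ is alternating, and $r=N=N_n$ by Lemma 8.2. This proves Theorem 1.1.

The numbers $x_a=1/L_a$ fall into pairs $x$, $1-x$. Rescale $F$ so that $\ell=\pi$, and put $\alpha=|2x-1|$. The two lengths of a pair are then $2\pi/(1\pm\alpha)$. This proves Theorem 1.2. \hb

\end{document}
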